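# Isolated boundary singularities for the p-Laplacian with absorption in Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borghol and Véron classified the positive solutions of $\Delta_Nu=u^q$ with an isolated boundary singularity in $C^2$ domains of $\mathbb R^N$. We give the classification for $\Delta_pu=g(u)$, for every $1<p<\infty$, in every bounded Lipschitz domain. It includes a necessary and sufficient condition for removability, uniqueness of the strong singularity, and its order of growth. We also prove that the $p$-Martin kernel is unique at every boundary point of a Lipschitz domain.

## 1. Introduction

Let $N\ge2$ and $1<p<\infty$. Let $\Omega\subset\mathbb R^N$ be a bounded Lipschitz domain with $0\in\partial\Omega$. Near $0$ we write $\Omega=\{x_N>\Phi(x')\}$, where $\Phi(0)=0$ and $\Phi$ is $L$-Lipschitz, $L\ge1$. We study weak solutions $u\in C^1(\Omega)\cap C(\overline\Omega\setminus\{0\})$ of

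$$\Delta_pu=g(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega\setminus\{0\}.\tag{P}$$

Here $g(s)=b(|s|)|s|^{p-2}s$, with $b>0$ on $(0,\infty)$, and for some $0<\sigma\le\sigma'$,

$$t^{\sigma}b(s)\le b(ts)\le t^{\sigma'}b(s)\qquad(s>0,\ t\ge1).\tag{1.1}$$

The model case is $g(s)=|s|^{q-1}s$ with $q>p-1$.

### Previous results

For $p=2$ and smooth $\Omega$, problem (P) was solved by Gmira and Véron [GV].

Borghol and Véron [BV] treated $p=N$, $C^2$ domains and power absorption. The singularity is removable if $q\ge2N-1$. Otherwise the positive solutions are the weakly singular solutions $u_k$, $0<k<\infty$, and one strongly singular solution. Their proof uses conformal invariance. For other $p$ they state the results in a half-space and leave general domains open. For the related equation $\Delta_pu=|\nabla u|^q$ with $p\le N$, the construction of weak singularities in [BGV] likewise needs $p=N$ or a locally flat boundary.

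For $p=2$ in Lipschitz domains, Marcus and Véron [MV] classified singularities at the vertex of a cone and found the critical exponent at points with a tangent cone. Ancona and Marcus [AM] characterized moderate solutions for general absorption terms and related arbitrary positive solutions to them. These works rely on linear potential theory.

For $g=0$, uniqueness of the positive solution of (P) up to a factor is the *$p$-Martin boundary problem*. It is classical for $p=2$ [HW]. Lewis and Nyström [LN] proved it for convex domains, for $C^1$ domains, and at sufficiently flat points of Lipschitz domains. Gkikas and Véron [GkV] proved uniqueness among separable functions in Lipschitz cones. Hara's boundary Harnack principle [H] holds in all uniform domains, but it gives comparability of kernels rather than proportionality. The obstacle is that the strong comparison principle is not known for $N\ge3$, $p\ne2$; see [FP].

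### New results

**Theorem A.** *There is a positive $p$-harmonic function $K$ in $\Omega$ that vanishes continuously on $\partial\Omega\setminus\{0\}$. It is unique up to a constant factor.*

For $k>0$ and small $R>0$ put

$$J(k,R)=\int_0^R r^{p-1}\,b\big(kK(re_N)\big)\,dr .$$

By (1.1), finiteness of $J$ does not depend on $k$ or $R$.

**Theorem B.**

1. *If $J=\infty$, the only solution of (P), of any sign, is $0$. More generally, let $f$ be continuous with $f(s)\operatorname{sgn}s\ge|g(s)|$ for large $|s|$. If $u\in C^1(\Omega)\cap C(\overline\Omega\setminus\{0\})$ solves $\Delta_pu=f(u)$ and its boundary values extend continuously to $0$, then $u$ extends continuously to $\overline\Omega$.*

2. *If $J<\infty$, then for each $k\in(0,\infty]$ there is exactly one positive solution $u_k$ of (P) with*
$$\lim_{\Omega\ni x\to0}u_k(x)/K(x)=k .$$
*These are all the positive solutions, and $u_k\uparrow u_\infty$ as $k\to\infty$.*

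3. *If $J<\infty$, define $\lambda(R)$ by $J(\lambda(R),R)=1$. Then $u_\infty(x)\asymp\lambda(|x|)K(x)$ near $0$. For $g(s)=|s|^{q-1}s$ this reads*
$$u_\infty(x)\asymp K(x)\Big(\int_0^{|x|}r^{p-1}K(re_N)^{q+1-p}\,dr\Big)^{-1/(q+1-p)}.$$

**Corollary C.**

1. *Suppose $\Phi(rx')/r\to\Phi_0(x')$ as $r\downarrow0$, and let $D=\{x_N>\Phi_0(x')\}$. The kernel of the cone $D$ is homogeneous of some degree $-\beta_D<0$. Let $g(s)=|s|^{q-1}s$ and $q_D=p-1+p/\beta_D$. If $q>q_D$, then $J=\infty$. If $q<q_D$, then $J<\infty$ and*
$$|x|^{p/(q+1-p)}u_\infty(x)-\omega(x/|x|)\to0\qquad(x\to0),$$
*where $|x|^{-p/(q+1-p)}\omega(x/|x|)$ is the unique positive solution of (P) in $D$ of this form, extended by zero.*

2. *Suppose $|\Phi(x')|\le C|x'|^{1+\alpha}$ for some $\alpha>0$. Let $\beta_*$ and $q_*$ be the exponents of the half-space. Then $K(re_N)\asymp r^{-\beta_*}$, and for every $g$ satisfying (1.1),*
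$$J<\infty\iff\int_1^\infty g(s)\,s^{-1-q_*}\,ds<\infty .$$

For $p=N$ we have $\beta_*=1$ and $q_*=2N-1$, so the three main theorems of [BV] are special cases. The criterion is sharper even in their setting. For example, if $g(s)=s^{2N-1}(\log s)^{-a}$ for large $s$, the singularity is removable exactly when $a\le1$.

To my knowledge, Theorem A is new for $N\ge3$, $p\ne2$. Theorem B is new for $p\neq2$, and for $p\notin\{2,N\}$ it is new already in smooth domains. For $p=2$ I make no claim on the existence criterion, in view of [MV, AM]. I do not know of an earlier proof, even for $p=2$, of the uniqueness and growth rate of $u_\infty$ at an arbitrary Lipschitz boundary point.

### Method

The difference of two solutions satisfies a linear equation that degenerates at critical points. We do not try to exclude such points. Away from the boundary we use cutoffs that are functions of the solution itself, so their gradients vanish where the equation degenerates. A Hessian estimate of Damascelli–Sciunzi type [DS] then supplies the Sobolev inequality needed for a De Giorgi iteration. Near the boundary we use [LN]. A different De Giorgi iteration for quotients, with a similar weighted Sobolev inequality at the boundary, appears in [H].

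## 2. Preliminaries

Put $\|x\|=\max\{|x'|,|x_N|/(2L)\}$, and assume $\Omega$ agrees with the epigraph of $\Phi$ in $\{\|x\|<R_0\}$. Write

$$\Omega_r=\Omega\cap\{\|x\|>r\},\qquad S_r=\Omega\cap\{\|x\|=r\},\qquad m_u(r)=\sup_{S_r}u,\qquad d(x)=x_N-\Phi(x').$$

The sets $\Omega_r$ are connected, and $d$ is comparable near $0$ to the distance to $\partial\Omega$.

Constants $c,C$, and those implied by $\asymp$, are *structural*: they depend only on $N,p,L,\sigma,\sigma'$ and on indicated parameters. All radii are below a sufficiently small structural multiple of $R_0$.

In Sections 2–4 and in Lemmas 5.1 and 5.2, $\Omega$ may also be a whole Lipschitz epigraph. Functions are then required to tend to $0$ at infinity.

We call $u$ **admissible in $\Omega_r$** if it is positive and $C^1$ there, vanishes continuously on $\partial\Omega\cap\{\|x\|>r\}$, and solves $\Delta_pu=g(u)$ for some $g$ satisfying (1.1), or for $g=0$. Dilations and multiplication by positive constants preserve admissibility.

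Let $\mathbf a(X)=|X|^{p-2}X$. For $(X,Y)\ne(0,0)$,

$$\mathbf a(X)-\mathbf a(Y)=A\,(X-Y),\tag{2.1}$$

where the matrix $A=\int_0^1D\mathbf a(Y+t(X-Y))\,dt$ is symmetric, with eigenvalues $\asymp(|X|+|Y|)^{p-2}$.

For a pair $u,v$ we write $G=|\nabla u|+|\nabla v|$. Integrals containing $G^{p-2}$ are taken over $\{G>0\}$. Since $G\le2|\nabla v|+|\nabla(v-u)|$,

$$G^p\le C|\nabla v|^p+CG^{p-2}|\nabla(v-u)|^2.\tag{2.2}$$

### Results we quote

**Standard theory** [HKM, S, T]. We use weak comparison, solvability of the Dirichlet problem in Lipschitz domains, and Caccioppoli's inequality. For nonnegative solutions of $\Delta_pu=Vu^{p-1}$ with bounded $V\ge0$, we use Harnack's inequality, interior $C^{1,\alpha}$ estimates, and Hölder decay at a Lipschitz boundary where $u=0$. We also use the Carleson estimate, which follows from Harnack's inequality and Hölder decay as in [CFMS]. Together these make normalized families of solutions compact, locally uniformly up to the boundary and in $C^1_{\rm loc}$ inside.

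**Keller–Osserman estimate** [VV]. If $w\ge0$ and $\Delta_pw\ge Bw^{p-1+\sigma}$ in the ball of centre $x$ and radius $s$, then $Bw(x)^\sigma\le Cs^{-p}$.

**Lewis–Nyström estimates** [LN, Theorem 2 and Lemma 4.28]. Let $D$ be an $L$-Lipschitz epigraph and $z\in\partial D$. Let $H,H'$ be positive and $p$-harmonic in $D\cap B(z,s)$, vanishing continuously on $\partial D\cap B(z,s)$. There are $c,C,\alpha_0>0$, depending only on $N,p,L$, such that for $x,y\in D\cap B(z,cs)$,

$$|\nabla H(x)|\ge \frac{cH(x)}{\operatorname{dist}(x,\partial D)},\qquad\Big|\log\frac{H(x)}{H'(x)}-\log\frac{H(y)}{H'(y)}\Big|\le C\Big(\frac{|x-y|}s\Big)^{\alpha_0}.\tag{LN}$$

**Planar critical points** [M]. A nonconstant $p$-harmonic function in a planar domain has isolated critical points.

### Basic estimates

**Lemma 2.1.** *There is a structural $\beta>(N-p)_+/(p-1)$ with the following property. If $u\ge0$ is continuous and $p$-subharmonic in $\Omega_r$ and vanishes on $\partial\Omega\cap\{\|x\|>r\}$, then $m_u(R)=\sup_{\Omega_R}u$, and*

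$$m_u(R')\le C(R/R')^\beta m_u(R)\qquad(r<R\le R').$$

*Proof.* The first assertion is the maximum principle. Extend $u$ by zero and put $\Gamma=|x|^{-(N-p)_+/(p-1)}$. By comparison, $M(R)=\sup_{S_R}u/\Gamma$ is nonincreasing.

The ball $B=B(-4Le_N,1/4)$ lies in $\{x_N<-L|x'|\}$. Let $H$ be $p$-harmonic in $\{1<\|x\|<3\}\setminus\overline B$, equal to $0$ on $\partial B$ and to $\Gamma$ on the rest of the boundary. The function $\Gamma$ is constant or has no critical points, so the strong maximum principle gives $H<\Gamma$ inside. Thus $H\le\vartheta\Gamma$ on $\{\|x\|=2\}$ for some $\vartheta<1$. Comparison with dilates of $H$ gives $M(2R)\le\vartheta M(R)$. Now iterate. ∎

**Lemma 2.2.** *There are structural $\gamma,\theta\in(0,1/4]$ such that the following hold for $u,v$ admissible in $\Omega_r$, possibly for different nonlinearities.*

(a) *For $\|x\|=R\ge4r$,*

$$R^pb(u(x))\le C,\qquad m_u(R)\le Cm_u(2R),\qquad |\nabla u|\le Cu/d,$$

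$$c\,(d/R)^{1/\gamma}\le u(x)/m_u(R)\le C(d/R)^{\gamma}.$$

(b) *For $\|x\|\geq4r$, we have $|\nabla u|\ge cu/d$ in the layer $\mathcal L=\{x\in\Omega: d(x)\le\theta\|x\|\}$.*

(c) *For $R\ge8r$, the function $x\mapsto\log(u/v)(Rx)$ on $1\le\|x\|\le2$ has a structural modulus of continuity and oscillation at most $C$.*

*Proof.* (a) Let $\|x\|\ge2r$ and $t=u(x)/2$. By (1.1), the zero extension of $w=(u-t)_+$ satisfies $\Delta_pw\ge b(t)t^{-\sigma}w^{p-1+\sigma}$ in $B(x,\|x\|/3)$. The Keller–Osserman estimate gives $b(u(x))\le C\|x\|^{-p}$. The remaining assertions are the standard estimates with $V=b(u)$.

(b) Suppose not. Then there are domains, admissible functions $u_j$ and points $x_j$ such that, with $d_j=d(x_j)$,

$$d_j/\|x_j\|\to0,\qquad d_j|\nabla u_j(x_j)|/u_j(x_j)\to0 .$$

The functions $u_j(x_j+d_j(y-e_N))/u_j(x_j)$ solve equations whose potentials tend to $0$ locally uniformly. A subsequence converges to a positive $p$-harmonic function $U$ in an $L$-Lipschitz epigraph, vanishing on its whole boundary, with $\nabla U(e_N)=0$. This contradicts (LN) with $s$ large.

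(c) Normalize $R=1$ and $m_u(1)=m_v(1)=1$. Let $F(s)=s-s^{1+\gamma}$. Where $d$ is small, (a) and (b) give

$$\Delta_pF(u)=F'(u)^{p-1}g(u)+(p-1)F'(u)^{p-2}F''(u)|\nabla u|^p\le u^{p-1}(C-cd^{1-p})<0 .$$

Take $z\in\partial\Omega$ with $1\le\|z\|\le2$, and $\tau$ small. Let $H$ be $p$-harmonic in $\Omega\cap B(z,\tau)$ with boundary values $u$. There $u$ is $p$-subharmonic, and $F(u)\ge(1-C\tau^{\gamma^2})u$ is $p$-superharmonic. Hence $u\le H\le(1+C\tau^{\gamma^2})u$.

The same holds for $v$. By (LN), the oscillation of $\log(u/v)$ in $\Omega\cap B(z,\tau^2)$ is at most $C(\tau^{\gamma^2}+\tau^{\alpha_0})$. Together with $|\nabla\log(u/v)|\le C/d$, this proves (c). ∎

The next lemma uses the test functions of [DS].

**Lemma 2.3.** *Let $u$ be admissible, $p-1<s<p$ and $2\le\ell\le2N/(N-1)$. If $\psi$ is Lipschitz with compact support in a bounded open subset $O$ of the domain of $u$, then*

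$$\big\||\nabla u|^{s/2}\psi\big\|_{L^\ell}^2\le C(N,p,s,\operatorname{diam}O)\int|\nabla u|^s|\nabla\psi|^2 .$$

*Proof.* By (1.1), $g$ is locally Lipschitz on $(0,\infty)$. So $u$ is $C^2$ on $\{\nabla u\ne0\}$, and there $u_i=\partial_iu$ is a weak solution of

$$\operatorname{div}(D\mathbf a(\nabla u)\nabla u_i)=\partial_i(g(u)).$$

Since $g$ is nondecreasing, $u_i\,\partial_i(g(u))\ge0$.

Put $a=s-p+1\in(0,1)$ and test with $\operatorname{sgn}(u_i)(|u_i|^a-\epsilon^a)_+\psi^2$, which has compact support in $\{\nabla u\ne0\}$. The term containing $g$ has a favourable sign, so Young's inequality gives

$$\int_{\{|u_i|>\epsilon\}}|\nabla u|^{p-2}|u_i|^{a-1}|\nabla u_i|^2\psi^2\le C\int|\nabla u|^s|\nabla\psi|^2 .$$

Now $|u_i|^{a-1}\ge|\nabla u|^{a-1}$, and $\nabla u_i=0$ a.e. on $\{u_i=0,\ \nabla u\ne0\}$. Letting $\epsilon\to0$ and summing over $i$,

$$\int_{\{\nabla u\ne0\}}|\nabla u|^{s-2}|D^2u|^2\psi^2\le C\int|\nabla u|^s|\nabla\psi|^2 .$$

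Apply Sobolev's inequality to $(|\nabla u|^{s/2}-\epsilon)_+\psi$ and let $\epsilon\to0$. ∎

## 3. A local maximum principle for quotients

Let $u,v$ be admissible in $\Omega_{1/8}$, with $m_v(1)=1$. Thus $v\le1$ in $\Omega_1$. Put

$$\xi=\min\Big\{1,\Big(\frac{2d}{\theta\|x\|}-1\Big)_+\Big\}.$$

Then $\xi=1$ off $\mathcal L$, and $\xi=0$ where $d\le\theta\|x\|/2$.

By Lemmas 2.1 and 2.2 there are structural $c_0>0$ and $\Lambda\ge8$ such that $v\ge2c_0$ on $\{1\le\|x\|\le2,\ \xi>0\}$, and $v\le c_0$ where $\|x\|\ge\Lambda/2$. Define

$$\Sigma=\Omega\cap\{1<\|x\|<\Lambda\},\qquad\phi(s)=\min\{1,(2-s/c_0)_+\},$$

$$\rho=\xi\,\phi(v)+(1-\xi)\min\{1,(\|x\|-2)_+\}.$$

Then $\rho=0$ for $1\le\|x\|\le2$, and $\rho=1$ for $\|x\|\ge\Lambda/2$. Moreover,

$$|\nabla\rho|\le Cd\,|\nabla v|/v\quad\text{a.e. in }\Sigma.\tag{3.1}$$

In $\mathcal L$ this follows from Lemma 2.2(b). Off $\mathcal L$ it follows from $\rho=\phi(v)$.

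Put

$$h=u/v,\qquad E_t=\{x\in\Sigma:|\rho-\tfrac12|<t\},\qquad E=E_{1/4},\qquad d\mu=d(x)^2G^p\,dx\ \text{ on }\Sigma .$$

**Proposition 3.1.** *Assume that $1/2\le h\le2$ at some point of $\Sigma$. Let $k\ge1/2$, and suppose that*

$$\Delta_pu\ge\Delta_p(lv)\ \text{ in }\Omega_1\cap\{u>lv\}\quad\text{for every }l\ge k.\tag{3.2}$$

*Then*

$$\sup_{\Omega_\Lambda}(h-k)_+\le C\Big(\int_E(h-k)_+^\gamma\,d\mu\Big)^{1/\gamma}.$$

*Proof.* By Lemma 2.2, $h\asymp1$ in $\Sigma$, and $G\asymp v/d$ in $\Sigma\cap\mathcal L$. By Caccioppoli's inequality,

$$\int_\Sigma G^p\le C.\tag{3.3}$$

**Step 1: a Sobolev inequality.** Fix $\kappa>1$ so close to $1$ that

$$p/\kappa>p-1,\qquad4\kappa-2\le\frac{2N}{N-1},\qquad(\kappa-1)(2+p/\gamma)\le1 .$$

Write $\mathcal E(\psi)=\int G^{p-2}|\nabla\psi|^2$. We claim that for Lipschitz $\psi$ with compact support in $\Sigma$,

$$\|\psi/v\|^2_{L^{2\kappa}(\mu)}\le C\mathcal E(\psi)+C\|\psi/v\|^2_{L^2(\mu)}.\tag{3.4}$$

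Let $\tau\le\theta/2$ be a small structural constant. Use a cutoff in $d$ to split $\psi$ into parts supported in $\{d\ge\tau\}$ and in $\{d\le2\tau\}$. On the overlap $G,v,d\asymp1$, so the cutoff error is bounded by the last term of (3.4). It therefore suffices to treat each part.

*Support in $\{d\ge\tau\}$.* Here $v\asymp1$ and $G\le C$. With $s=p/\kappa>p-2$ we have $|\nabla u|^s+|\nabla v|^s\le CG^{p-2}$. Apply Lemma 2.3 to $u$ and to $v$ with $\ell=2\kappa$. This gives $(\int G^p|\psi|^{2\kappa})^{1/\kappa}\le C\mathcal E(\psi)$.

*Support in $\{d\le2\tau\}$.* Test the equation for $v$ with $\psi^2/v$. Since $0\le\Delta_pv\le Cv^{p-1}$,

$$\int|\nabla v|^p\frac{\psi^2}{v^2}\le2\int|\nabla v|^{p-1}|\nabla\psi|\frac{|\psi|}v+C\int v^{p-2}\psi^2 .$$

On the support, $v^{p-2}\le C\tau^p|\nabla v|^p/v^2$. For small $\tau$ the last term is absorbed, and we obtain

$$\int(v/d)^{p-2}\psi^2/d^2\le C\mathcal E(\psi).$$

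Put $\Psi=(v/d)^{(p-2)/2}\psi$. As $|\nabla\log(v/d)|\le C/d$, we get $\|\nabla\Psi\|_2^2+\|\Psi/d\|_2^2\le C\mathcal E(\psi)$. Also $v^pd^{2-p}\ge cd^{2+p/\gamma}$. Hence

$$\int|\psi/v|^{2\kappa}d\mu\le C\int|\Psi|^{2\kappa}(v^pd^{2-p})^{1-\kappa}\le C\int\frac{|\Psi|^{2\kappa}}d\le C\|\Psi/d\|_2\|\Psi\|_{4\kappa-2}^{2\kappa-1}\le C\mathcal E(\psi)^\kappa .$$

This proves (3.4).

**Step 2: an energy inequality.** Let $1/8\le t<t'\le1/4$ and $k\le l\le\sup_\Sigma h$, so that $l\asymp1$. Choose $\zeta=\zeta_0(\rho)\in[0,1]$, equal to $1$ on $E_t$ and to $0$ off $E_{t'}$, with $|\zeta_0'|\le C/(t'-t)$.

Put $w=(u-lv-\epsilon)_+$ and test (3.2) with $w\zeta^2$. By (2.1) and (3.1),

$$\mathcal E(w\zeta)\le C\int G^{p-2}w^2|\nabla\zeta|^2\le\frac C{(t'-t)^2}\int_{E_{t'}}(h-l)_+^2\,d\mu .$$

Use (3.4) and let $\epsilon\to0$:

$$\|(h-l)_+\|_{L^{2\kappa}(E_t,\mu)}\le\frac C{t'-t}\|(h-l)_+\|_{L^2(E_{t'},\mu)}.\tag{3.5}$$

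For $l>\sup_\Sigma h$ this is trivial.

**Step 3: iteration.** For $T>0$ put

$$l_n=k+T(1-2^{-n}),\qquad t_n=t+2^{-n}(t'-t),\qquad Y_n=T^{-2}\int_{E_{t_n}}(h-l_n)_+^2\,d\mu .$$

By (3.5) and the inequalities of Hölder and Chebyshev,

$$Y_{n+1}\le C\,16^n(t'-t)^{-2}Y_n^{2-1/\kappa}.$$

So $Y_n\to0$ if $Y_0\le c(t'-t)^{2\nu}$, where $\nu=\kappa/(\kappa-1)$. Therefore

$$(h-k)_+\le C(t'-t)^{-\nu}\|(h-k)_+\|_{L^2(E_{t'},\mu)}\tag{3.6}$$

holds $\mu$-a.e. in $E_t$. By continuity it holds on $E_t\cap\overline{\{G>0\}}$.

From any other point of $E_t$, move in the direction $-e_N$ until the first point of $\overline{\{G>0\}}$. Along this segment $u$, $v$ and $\rho=\phi(v)$ are constant, so the segment stays in $E_t$ and ends before $\partial\Omega$. Thus (3.6) holds everywhere in $E_t$.

Let $P(t)=\sup_{E_t}(h-k)_+$ and $I=\int_E(h-k)_+^\gamma d\mu$. Then (3.6) gives

$$P(t)\le C(t'-t)^{-\nu}P(t')^{1-\gamma/2}I^{1/2}\le\tfrac12P(t')+C(t'-t)^{-2\nu/\gamma}I^{1/\gamma}.$$

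Since $P$ is bounded, the usual iteration lemma yields $P(1/8)\le CI^{1/\gamma}$.

Finally, let $l=k+P(1/8)$. Then $u\le lv$ on the boundary of $\{x\in\Omega_1:\rho>1/2\}$. By (3.2) and comparison, $u\le lv$ in this set, which contains $\Omega_\Lambda$. ∎

Taking $k=1-\delta$ gives the following consequence.

**Corollary 3.2.** *There is a structural $\mu_0>0$ with the following property. Suppose $u\le v$, and the hypotheses of Proposition 3.1 hold with $k=1-\delta$, where $0<\delta\le1/2$. If $\mu(E\cap\{h>1-\delta\})\le\mu_0$, then $h\le1-\delta/2$ in $\Omega_\Lambda$.*

## 4. Proof of Theorem A

Let $x_R\in\mathcal L$ be the point with $x_R'=2Re_1$ and $d(x_R)=\theta R$.

**Lemma 4.1.** *Let $u\le v$ be admissible and $p$-harmonic in $\Omega_{R/8}$, and let $0<\delta<1$. If $u(x_R)\le(1-\delta)v(x_R)$, then $u\le(1-c\delta)v$ in $\Omega_{\Lambda R}$.*

*Proof.* Normalize $R=1$ and $m_v(1)=1$. If $u<v/2$ throughout $\Sigma$, comparison gives the result. Otherwise Section 3 applies. By (2.1), $w=v-u\ge0$ solves $\operatorname{div}(A\nabla w)=0$, with $A\asymp G^{p-2}$.

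**Step 1: the boundary layer.** For each small $\eta>0$,

$$w\ge c_\eta\delta\quad\text{on }\mathcal L\cap\{d\ge\eta,\ 2\le\|x\|\le1/\eta\}.\tag{4.1}$$

Indeed, by Lemma 2.2 and the $C^{1,\alpha}$ estimate, $G\asymp v(x)/d(x)$ on $B(x,cd(x))$ for $x$ in this set. So the linear Harnack inequality applies to $w$ on these balls. For $N\ge3$ the set is connected, and (4.1) follows by a chain of balls starting at $x_R$.

For $N=2$ the set has two components. They can be joined by a path in $\Sigma$ of length at most $C$ on which $d\ge c$ and $|\nabla v|\ge c$. To see this, suppose no structural constants work. A sequence of counterexamples has a subsequence converging in $C^1_{\rm loc}$ to a nonconstant $p$-harmonic function in a limiting shell. Its critical points are isolated, so some polygonal path between the components avoids them. This path works for all late terms of the subsequence, a contradiction. So (4.1) also holds for $N=2$.

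**Step 2: a logarithmic estimate.** For $0<t<c_0/2$, define on $\Omega_1$

$$\zeta=\xi\,\phi(v)\min\{1,(v/t-1)_+\}.$$

By Lemma 2.1, $\zeta$ is supported in $\{2\le\|x\|\le Ct^{-1/\beta},\ d\ge\theta\|x\|/2\}$. As in (3.1), $|\nabla\zeta|\le C_tG$. For $0<\tau<1/2$, test the equation for $w$ with $\zeta^2/(w+\tau\delta)$:

$$\int G^{p-2}\frac{|\nabla w|^2}{(w+\tau\delta)^2}\zeta^2\le C\int G^{p-2}|\nabla\zeta|^2\le C_t .\tag{4.2}$$

Put

$$\psi=\min\Big\{1,\frac2{|\log\tau|}\log_+\frac{\sqrt\tau\,\delta}w\Big\}.$$

Thus $\psi=1$ where $w\le\tau\delta$, and $\psi=0$ where $w\ge\sqrt\tau\,\delta$. By (4.2) and the Cauchy–Schwarz inequality,

$$\int\zeta|\nabla v|^{p-1}|\nabla\psi|\le C_t/|\log\tau| .$$

If $\tau$ is small in terms of $t$, then (4.1) shows that $\psi=0$ on $\mathcal L\cap\operatorname{supp}\zeta$.

**Step 3: conservation of flux.** Test $\Delta_pv=0$ with $\psi\zeta$. The term containing $\nabla\xi$ vanishes. With all integrals over $\Omega_1$, we get

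$$\frac1{c_0}\int_{\{c_0<v<2c_0\}}\psi\xi|\nabla v|^p\le\frac1t\int_{\{t<v<2t\}}\xi|\nabla v|^p+\frac{C_t}{|\log\tau|}.\tag{4.3}$$

On $\{\xi>0\}$ we have $|\nabla v|\le Cv/\|x\|$. So the first term on the right is at most

$$e(t):=Ct^{p-1}\int_{\{1<\|x\|<Ct^{-1/\beta}\}}\|x\|^{-p}dx .$$

Because $\beta(p-1)>N-p$, we have $e(t)\to0$ as $t\to0$.

**Step 4: conclusion.** Let $Z=E\cap\{h>1-\tau\delta\}$. On $Z$ we have $w<\tau\delta$. On $Z\setminus\mathcal L$ we also have $\psi=\xi=1$, $c_0<v<2c_0$ and $\zeta>1/4$. By (2.2), (4.2) and (4.3),

$$\mu(Z\setminus\mathcal L)\le Ce(t)+C_t/|\log\tau|+C_t\tau^2 .$$

If $\eta<1/\Lambda$ and $\tau<c_\eta$, then $Z\cap\mathcal L\subset\{d<\eta\}$ by (4.1). Hence $\mu(Z\cap\mathcal L)\le C\eta^2$ by (3.3).

Choose $t$ and $\eta$, and then $\tau$, so that $\mu(Z)\le\mu_0$. These choices are structural. Corollary 3.2 gives $h\le1-\tau\delta/2$ in $\Omega_\Lambda$. ∎

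*Proof of Theorem A.* For existence, take the $p$-harmonic function in $\Omega_r$ with boundary values $d$ on $S_r$ and $0$ elsewhere. Normalize it at a fixed point and let $r\to0$ along a subsequence, using Lemma 2.2(a).

For uniqueness, let $u,v$ be two kernels. By Lemma 2.2(c) and comparison, $\sup_{\Omega_r}u/v\le C\inf_{\Omega_r}u/v$ for all small $r$. Thus $a_-=\inf_\Omega u/v$ and $a_+=\sup_\Omega u/v$ lie in $(0,\infty)$.

Suppose $a_-<a_+$. After interchanging $u$ and $v$ if necessary, $(u/v)(x_R)\le\sqrt{a_-a_+}$ along a sequence $R\to0$. Apply Lemma 4.1 to $u\le a_+v$, with $\delta=1-\sqrt{a_-/a_+}$. Letting $R\to0$ gives $u\le(1-c\delta)a_+v$ in $\Omega$, a contradiction. ∎

The uniqueness proof applies equally to a whole epigraph.

## 5. The effect of absorption over one scale

For a positive solution of $\Delta_pu=g(u)$, put

$$\varepsilon_u(R)=R^p\,b(m_u(R)).$$

This quantity is unchanged by our normalizations. By Lemma 2.2(a), $\varepsilon_u\le C$ and $\varepsilon_u(2R)\asymp\varepsilon_u(R)$.

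The estimates in Lemmas 5.1 and 5.3 are both linear in the size of the absorption. This is what makes the criterion sharp.

**Lemma 5.1.** *Let $u\le v$ be admissible in $\Omega_r$, with $\Delta_pu=g(u)$ and $\Delta_pv\le\vartheta g(v)$, where $0\le\vartheta<1$. Then*

$$u\le\big(1-c_\vartheta\,\varepsilon_u(8r)\big)v\quad\text{in }\Omega_{8\Lambda r}.$$

*Proof.* Normalize $8r=1$ and $m_v(1)=1$, and write $\varepsilon=\varepsilon_u(1)$. Constants may depend on $\vartheta$. Fix $k_1\in[1/2,1)$ with $k_1^{p-1+\sigma'}>\vartheta$. For $k_1\le l\le1$, (1.1) gives

$$\Delta_p(lv)\le\vartheta g(v)\le g(lv).$$

Hence (3.2) holds with $k=k_1$. If $h\le k_1$ throughout $\Sigma$, comparison and $\varepsilon\le C$ finish the proof. Otherwise Section 3 applies.

By (3.3), we can fix $\eta>0$ with $\mu(\{d<\eta\}\cup\{G<\eta\})\le\mu_0$. Let $x\in E$ satisfy $d(x)\ge\eta$, $G(x)\ge\eta$ and $h(x)>(1+k_1)/2$. On a ball $B(x,c)$ we have $G\asymp1$, $v\asymp1$ and $h\ge k_1$. There $w=v-u\ge0$ satisfies the uniformly elliptic inequality

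$$-\operatorname{div}(A\nabla w)\ge g(u)-\vartheta g(v)\ge(k_1^{p-1+\sigma'}-\vartheta)g(v)\ge c\varepsilon .$$

The lower bound for the Green function of a uniformly elliptic operator [LSW] gives $w(x)\ge c\varepsilon$.

Thus $h\le1-\delta$ on $E\cap\{d\ge\eta,\ G\ge\eta\}$, where $\delta=c\varepsilon\le(1-k_1)/2$. Apply Corollary 3.2. ∎

**Lemma 5.2.** *Let $U,V$ be positive solutions of (P). If $U/V$ is bounded and $\int_0\varepsilon_U(r)\,dr/r=\infty$, then $U\le V$.*

*Proof.* The function $\ell(r)=\sup_{\Omega_r}U/V$ is bounded and nonincreasing. Suppose $\ell(R)>1$ for some small $R$. For $r\le R$, the function $v=\ell(r)V$ satisfies $\Delta_pv\le\ell(R)^{-\sigma}g(v)$. By Lemma 5.1,

$$\ell(8\Lambda r)\le(1-c\,\varepsilon_U(r))\,\ell(r),$$

with $c$ independent of $r$. Iterate along $r_j=(8\Lambda)^{-j}R$. Since $\sum_j\varepsilon_U(r_j)=\infty$, we get $\ell(R)=0$, a contradiction. ∎

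From now on $\Omega$ is bounded.

**Lemma 5.3.** *There is a structural $\Lambda_1\ge8$ with the following property. Let $u\le v$ be admissible and $p$-harmonic in $\Omega_r$, and put $w=v-u$. Suppose*

$$\int_{\Omega_r\cap\{w<t\}}G^{p-2}|\nabla w|^2\le Mt\,r^{N-p}m_v(8r)^{p-1}\quad\text{for all }t>0 .$$

*Then $w\le CMv$ in $\Omega_{\Lambda_1r}$.*

*Proof.* We may assume $M\le1$. Let $s\le1/2$ be a small structural constant, fixed below. Normalize so that $8r=s$ and $m_v(1)=1$. The right side of the hypothesis is then at most $CMt$. By Caccioppoli's inequality, $\int_{\Omega_s}G^p\le C$. Put

$$\chi=\min\{1,(\|x\|/s-1)_+\},\qquad\zeta=(2\chi-v^\gamma)_+ .$$

We claim that $\nabla v\cdot\nabla\zeta\le0$ a.e. Only points with $s<\|x\|<2s$ and $v^\gamma<2$ need checking. There Lemmas 2.1 and 2.2(a) give $v^\gamma\ge cs^{-\beta\gamma}d/s$, with $c$ independent of $s$. For small $s$, such points therefore lie in $\mathcal L$, and

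$$|\nabla v^\gamma|\ge cv^\gamma/d\ge cs^{-1-\beta\gamma}\ge2/s\ge2|\nabla\chi| .$$

This proves the claim and fixes $s$.

In $\Omega_1$ we have $-\nabla v\cdot\nabla\zeta\ge\gamma|\nabla v|^2$. Let $\psi=\min\{w,t\}$. Test $\Delta_pv=0$ with $(\psi-\epsilon)_+\zeta$, and let $\epsilon\to0$:

$$\gamma\int_{\Omega_1}\psi|\nabla v|^p\le2\int_{\Omega_s}|\nabla v|^{p-1}|\nabla\psi|\le C\sqrt{Mt}.\tag{5.1}$$

If $u<v/2$ throughout $\Sigma$, then (5.1) with $t=1$ and Lemma 2.2 give $M\ge c$. The conclusion is then trivial.

Otherwise $u\asymp v$ in $\Sigma$. Since $w<1$ there, (2.2), (5.1) and the hypothesis give

$$\int_{\Sigma\cap\{w>t\}}G^p\le C\min\{1,\sqrt{M/t}\}\qquad(0<t\le1).$$

Integrate against $\gamma t^{\gamma-1}dt$. As $\gamma\le1/4$, this yields $\int_\Sigma w^\gamma G^p\le CM^\gamma$. Since $u^\gamma\ge cd$ in $\Sigma$,

$$\int_\Sigma(v/u-1)^\gamma\,d\mu\le CM^\gamma .$$

Divide both functions by $m_u(1)\asymp1$, and apply Proposition 3.1 with $k=1$ and the roles of $u,v$ interchanged. We get $v/u-1\le CM$ in $\Omega_\Lambda$. So $\Lambda_1=8\Lambda/s$ works. ∎

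## 6. Proof of Theorem B

Write $m=m_K$, so that $m(r)\asymp K(re_N)$. For a positive solution $u$ of (P), put

$$k_u(r)=\sup_{\Omega_r}u/K=\sup_{S_r}u/K .$$

The suprema agree because positive multiples of $K$ are supersolutions. As $r\downarrow0$, $k_u(r)$ increases to a limit $k_u(0)\in(0,\infty]$. By Lemma 2.2(c),

$$u\asymp k_u(r)K\ \text{ on }S_r,\qquad k_u(2r)\asymp k_u(r),\qquad\varepsilon_u(r)\asymp r^pb\big(k_u(r)m(r)\big).\tag{6.1}$$

**Lemma 6.1.** *Every positive solution satisfies $J(k_u(R),R)\le C$.*

*Proof.* Lemma 5.1, with $v=k_u(r)K$ and $\vartheta=0$, gives

$$k_u(8\Lambda r)\le(1-c\,\varepsilon_u(r))\,k_u(r).$$

Put $k=k_u(R)$. For $r\le R/(8\Lambda)$, (1.1) and (6.1) give

$$k_u(8\Lambda r)^{-\sigma}-k_u(r)^{-\sigma}\ge c\,\varepsilon_u(r)k_u(r)^{-\sigma}\ge c\,k^{-\sigma}r^pb(km(r)).$$

Sum over $r=(8\Lambda)^{-j}R$, $j\ge1$. The result is $k^{-\sigma}\ge ck^{-\sigma}J(k,R)$. ∎

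**Lemma 6.2.** *There is a structural $\delta_0\in(0,1)$ such that, if $J(k,R)\le\delta_0$, then (P) has a positive solution $u\le kK$ with $k_u(R)\ge ck$.*

*Proof.* Replacing $K$ by $kK$, assume $k=1$. Put $r_j=2^{-j}R$ and $\varepsilon_j=r_j^pb(m(r_j))$. Then $\sum_{j\ge0}\varepsilon_j\le C\delta_0$.

Fix a large $n$. Let $u^n$ solve $\Delta_pu^n=g(u^n)$ in $\Omega_{r_n}$ with boundary values $K$. For $0\le j\le n$, let $z_j$ have the same boundary values and solve

$$\Delta_pz_j=g(u^n)\mathbf 1_{\{\|x\|<r_j\}}\quad\text{in }\Omega_{r_n}.$$

By comparison, $0<u^n\le z_0\le\dots\le z_n=K$.

Both $z_j$ and $z_{j+1}$ are $p$-harmonic in $\Omega_{r_j}$. Let $w=z_{j+1}-z_j$ and $G=|\nabla z_j|+|\nabla z_{j+1}|$. Testing the difference of their equations with $\min\{w,t\}$ gives

$$\int_{\{w<t\}}G^{p-2}|\nabla w|^2\le Ct\int_{\{r_{j+1}<\|x\|<r_j\}}g(K)\le C\varepsilon_j\,t\,r_j^{N-p}m(r_j)^{p-1}.\tag{6.2}$$

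We prove by downward induction on $j$ that

$$z_j\ge\Big(1-C_1\sum_{i=j}^{n-1}\varepsilon_i\Big)K\ge\frac K2\quad\text{in }\Omega_{\Lambda_1r_j}.\tag{6.3}$$

This is clear for $j=n$. If it holds for $j+1$, then

$$m_{z_{j+1}}(8r_j)\ge m_{z_{j+1}}(\Lambda_1r_j)\ge\tfrac12m(\Lambda_1r_j)\ge c\,m(r_j).$$

So (6.2) and Lemma 5.3 give $z_{j+1}-z_j\le C_1\varepsilon_jK$ in $\Omega_{\Lambda_1r_j}$, with $C_1$ structural. Choosing $\delta_0$ so that $C_1\sum_j\varepsilon_j\le1/2$ closes the induction.

By (6.3), $m_{z_0}(R)\ge m_{z_0}(2\Lambda_1R)\ge c\,m(R)$. Since $z_0$ is $p$-subharmonic, Lemma 2.1 gives a structural $\tau\in(0,1)$ with $m_{z_0}(\tau R)\ge2m(R)$ whenever $r_n<\tau R$.

In $\Omega\cap\{r_n<\|x\|<R\}$, the functions $z_0$ and $u^n$ have the same $p$-Laplacian. On the boundary of this set, $z_0\le u^n+m(R)$. So the same inequality holds inside, and $m_{u^n}(\tau R)\ge m(R)$.

The functions $u^n$ decrease to a solution $u\le K$ of (P) with $m_u(\tau R)\ge m(R)$. It is positive by Harnack's inequality, and $k_u(R)\ge c$ by Lemma 2.2(a). ∎

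### Part 1: removability

Let $J=\infty$. By Lemma 6.1, (P) has no positive solution.

Let $w\ge0$ be a subsolution that is continuous on $\overline\Omega\setminus\{0\}$ and vanishes on $\partial\Omega\setminus\{0\}$. The solutions in $\Omega_r$ with boundary values $w$ increase as $r\downarrow0$. By the Keller–Osserman bound they converge to a solution of (P) above $w$. This solution is positive or zero, so $w=0$. Taking $w=(\pm u)_+$ proves the first assertion.

For the second assertion, take $w=(\pm u-M)_+$ with $M$ large. This shows that $u$, and hence $\Delta_pu$, is bounded. Subtract a constant so that the boundary values tend to $0$ at the origin.

Suppose $\ell=\limsup_{x\to0}u>0$, and choose $x_j\to0$ with $u(x_j)\to\ell$. By the interior and boundary estimates, a subsequence of $u(\|x_j\|\,\cdot)$ converges to a $p$-harmonic function in an epigraph. The limit vanishes on the boundary away from $0$, is at most $\ell$, and equals $\ell$ at an interior point. This contradicts the strong maximum principle. The same argument applies to $-u$.

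### Parts 2 and 3: classification

Now let $J<\infty$.

**The limit of $u/K$ exists.** Let $u$ be a positive solution and $k=k_u(0)$. If $k=\infty$, then $u/K\to\infty$ by (6.1).

If $k<\infty$, then $\varepsilon_u(r)\le CJ(k,r)\to0$. Along a subsequence of any sequence $r\to0$, the domains $\Omega/r$ converge to an epigraph. The functions $u(r\,\cdot)/m_u(r)$ and $K(r\,\cdot)/m(r)$ converge to positive $p$-harmonic functions there. These limits vanish on the boundary away from $0$ and, by Lemma 2.1, at infinity. They are proportional by Section 4.

With Lemma 2.2(c), this shows that the oscillation of $\log(u/K)$ on $S_r$ tends to $0$. Hence $u/K\to k$.

**Finite $k$.** Suppose $u,v$ are positive solutions with $k_u(0)\le k_v(0)$ and $k_u(0)<\infty$. For $\epsilon>0$, the supersolution $(1+\epsilon)v$ exceeds $u$ near $0$, hence everywhere. So $u\le v$. This gives uniqueness and monotonicity in $k$.

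Given $k\in(0,\infty)$, Lemma 6.2, applied with a large multiple of $k$ and a small $R$, gives a solution $u$ with $k\le k_u(0)<\infty$. Then $ku/k_u(0)$ is a subsolution below $kK$. The solutions in $\Omega_r$ with boundary values $kK$ decrease, as $r\downarrow0$, to a solution between these two functions. This is $u_k$.

By the Keller–Osserman bound, $u_k$ increases as $k\to\infty$ to a solution $u_\infty$. It satisfies $u_\infty/K\to\infty$.

**The growth rate.** Let $U$ be any positive solution with $k_U(0)=\infty$. By (1.1), $J(tk,R)\ge t^\sigma J(k,R)$ for $t\ge1$. So Lemma 6.1 gives $k_U(R)\le C\lambda(R)$.

Lemma 6.2 applies with $k=\delta_0^{1/\sigma}\lambda(R)$, and the solution it provides lies below $U$. Thus $k_U(R)\ge c\lambda(R)$. By (6.1),

$$U(x)\asymp\lambda(|x|)K(x)\quad\text{near }0.\tag{6.4}$$

**Uniqueness for $k=\infty$.** For every small $R$,

$$\int_0^R\varepsilon_U(r)\frac{dr}r\ge cJ(k_U(R),R)\ge c .$$

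The tails of this integral do not tend to $0$, so it diverges. By (6.4) and comparison, any two solutions with $k=\infty$ have bounded ratio. Lemma 5.2, applied in both orders, shows that they coincide. This completes the proof of Theorem B. ∎

## 7. Proof of Corollary C

In this section constants may depend on $\Omega$.

**Part 1.** Every limit of $K(r\,\cdot)/m(r)$ as $r\to0$ is a normalized kernel of $D$. By Section 4 there is only one, $K_D$. Its dilates are multiples of it, so it is homogeneous of some degree $-\beta_D$. Lemma 2.1 gives $\beta_D>0$. In particular, $m(r/2)/m(r)\to2^{\beta_D}$.

Put $\sigma=q+1-p$. The ratio of successive dyadic terms $r^pm(r)^\sigma$ tends to $2^{\sigma\beta_D-p}$. So $J=\infty$ if $q>q_D$. If $q<q_D$, then $J(1,R)\asymp R^pm(R)^\sigma$, and (6.4) gives $m_{u_\infty}(R)\asymp R^{-p/\sigma}$.

Every limit $U$ of $r^{p/\sigma}u_\infty(r\,\cdot)$ therefore solves (P) in $D$, with $m_U(R)\asymp R^{-p/\sigma}$ for all $R>0$. Any two such solutions have bounded ratio by Lemma 2.2(c), and $\varepsilon_U\asymp1$. By Lemma 5.2 there is only one. It is thus invariant under $U\mapsto r^{p/\sigma}U(r\,\cdot)$, so it is separable. The whole family converges to it, uniformly on the unit sphere after extension by zero.

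**Part 2.** Let $P$ be the half-space kernel, extended oddly in $x_N$. It is $p$-harmonic in $\mathbb R^N\setminus\{0\}$. Its gradient does not vanish, by homogeneity off $\{x_N=0\}$ and by Hopf's lemma on that hyperplane. Hence $P$ is smooth. The operator $\mathcal A=\operatorname{div}(D\mathbf a(\nabla P)\nabla\,\cdot)$ satisfies $\mathcal AP=0$.

Fix $0<a<\min\{1,\alpha/\beta_*\}$. On the cone $\mathcal C=\{P\ge-\frac\tau2|x|^{-\beta_*}\}$, put

$$Z=P+\tau|x|^{-\beta_*},\qquad Q=Z^{1-a}.$$

On the unit sphere $\mathcal AZ=O(\tau)$. For a small fixed $\tau>0$ we therefore have, on $\mathcal C\cap\{|x|=1\}$,

$$\mathcal AQ=(1-a)Z^{-1-a}\big(Z\mathcal AZ-a\,D\mathbf a(\nabla P)\nabla Z\cdot\nabla Z\big)<0 .$$

Since $(P\pm Q)(rx)=r^{-\beta_*}(P\pm r^{a\beta_*}Q)(x)$, linearization shows that $P+Q$ is $p$-superharmonic and $P-Q$ is $p$-subharmonic in $\mathcal C$ near $0$.

Near $0$ we have $|P|\le C|x|^{\alpha-\beta_*}$ on $\partial\Omega$, and $P\ge-C|x|^{\alpha-\beta_*}$ in $\Omega$. So for $0<\|x\|\le R$ with $R$ small, $\overline\Omega$ lies in $\mathcal C$, we have $P+Q\ge0$ in $\overline\Omega$, and $P-Q\le0$ on $\partial\Omega$.

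Let $H_r$ be $p$-harmonic in $\Omega_r$, with boundary values $(P-Q)_+$ on $S_r$ and $0$ elsewhere. By comparison,

$$P-Q-\sup_{S_R}|P|\le H_r\le P+Q+m_{H_r}(R)\qquad(r<\|x\|<R).$$

By Lemma 2.1, $m_{H_r}(cR)\ge2m_{H_r}(R)$ for a small fixed $c$ and all $r<cR$. The upper bound then shows that $m_{H_r}(R)$ is bounded as $r\to0$. A subsequence of $H_r$ converges to a kernel $H$ with $|H-P|\le Q+C$ near $0$.

By Theorem A, $K(re_N)\asymp r^{-\beta_*}$. The substitution $s=r^{-\beta_*}$ in $J$ gives the stated criterion. ∎

**Example.** At $q=q_D$ the tangent cone does not decide removability. Take $N=p=2$ and $q=3$, which is removable in smooth domains. Near $0$ let

$$\Omega=\{re^{it}:|t|<t(r)\},\qquad-t(r)\tan t(r)=\log(1/r),\quad t(r)\in(\pi/2,\pi).$$

Then $t(r)\to\pi/2$ and $rt'(r)\to0$, so the boundary is $C^1$. The function $\operatorname{Re}\big(1/(z\log(1/z))\big)$ is positive and harmonic in $\Omega$ near $0$, and it vanishes on the boundary there. It differs from a kernel by a bounded function. Thus $K\asymp1/(r\log(1/r))$ along the inner normal, and

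$$J(1,R)\asymp\int_0^R\frac{dr}{r\log^2(1/r)}<\infty .$$

So the singularity is not removable, and $u_\infty\asymp r^{-1}(\log(1/r))^{-1/2}$ along the inner normal.
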